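\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,algorithm,algpseudocode}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\eps}{\epsilon}
\newcommand{\Span}{\textnormal{\textsc{Span}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\spn}{span}

\title{Tolerant Testing of Stabilizer Nullity in Polynomial Time\\ via Submodular Minimization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An $n$-qubit state has \emph{stabilizer nullity} at most $t$ if it lies in a stabilizer code with $t$ logical qubits. Nullity is testable in polynomial time, but the known testers and learners that withstand a constant amount of noise pay a price exponential in $t$. We remove this price, for arbitrary mixed states, by allowing more than $t$ logical qubits. Some slack of this kind is necessary unless learning parity with noise is easy.

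Our first result is a $\poly(n,1/\eps)$-time algorithm that distinguishes states of fidelity $1-\eps$ with nullity $t$ from states of fidelity $1-O(\eps/\alpha)$ with nullity $(1+\alpha)t$. It is based on minimizing submodular functions in which a bound on dimension is replaced by a linear penalty.

Our second result covers every constant fidelity. In time $\poly(n,1/\eps)$, we find a code with $O((t+1)/\eps)$ logical qubits whose fidelity with the input is at least that of the best code with $t$ logical qubits, minus $\eps$.

Finally, we deduce that pseudorandom states cannot be approximated to any constant fidelity by circuits with $o(n)$ non-Clifford gates.
\end{abstract}

\section{Introduction}

An $n$-qubit state has \emph{stabilizer nullity} at most $t$, or \emph{stabilizer dimension} at least $n-t$, if it is fixed by a group of $2^{n-t}$ commuting Pauli operators. Equivalently, it is supported on a stabilizer code with $t$ logical qubits. Nullity is a basic measure of the non-Clifford resources in a state~\cite{BCHK20}. A state prepared by Clifford gates and $k$ other single-qubit gates has nullity at most $2k$, and a state of nullity $t$ can be learned in time $\poly(n,2^t)$~\cite{GIKL25}.

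Nullity has also been studied in property testing. Grewal, Iyer, Kretschmer and Liang~\cite{GIKL25} gave a tester that uses $O(n/\eps)$ copies and polynomial time for \emph{every} $t$. Thus the structure of a state can be detected long after the state has become too complex to learn.

That tester relies on none of its samples being corrupted, so it is only guaranteed to accept states of infidelity $O(\eps/n)$. Since an arbitrarily small perturbation can raise the nullity to $n$, the meaningful question for a noisy state is the \emph{tolerant} one, in the sense of Parnas, Ron and Rubinfeld~\cite{PRR06}. It concerns the quantity
\[
F_t(\rho)=\max\{\tr(\Pi\rho):\ \Pi\text{ projects onto a stabilizer code with at most $t$ logical qubits}\},
\]
which is the largest fidelity of $\rho$ with a state of nullity at most $t$.

Previous work on this question has a cost exponential in $t$. Chen, Gong, Ye and Zhang~\cite{CGYZ25} gave an agnostic learner that runs in time $n^3(2^t/\tau)^{O(\log(1/\eps))}$ when $F_t(\rho)\ge\tau$. Arunachalam, Dutt, Grewal and Gupte~\cite{ADGG26} recently obtained an improper learner with time $\poly(n,2^t,1/\eps)$. The tolerant tester of Arunachalam and Dutt~\cite{AD25} is derived from a tester for stabilizer fidelity, and loses factors exponential in $t$. For the special case of global depolarizing noise, Tang and Steckmann~\cite{TS26} and Zabokritskiy~\cite{Zab26} learn a group containing all stabilizers of the noiseless state, in time $2^t$ times a polynomial. To our knowledge, no polynomial-time tester with constant tolerance was known for $t$ between $\omega(\log n)$ and $o(n)$, even if it need only reject states that are far from nullity $100t$.

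\subsection{Our results}

We give such testers, and they also find the code. The input is an arbitrary mixed state, and nothing is assumed about the noise. Our first result is for states of high fidelity.

\begin{theorem}\label{thm:high}
There is an algorithm that takes copies of an $n$-qubit state $\rho$ and parameters $1\le t\le n$, $\alpha\in(0,1]$ and $\eps\in(0,\alpha/320]$, and has the following guarantees with probability at least $9/10$.
\begin{itemize}
\item If $F_t(\rho)\ge1-\eps$, it accepts and outputs a code $\Pi$ with at most $(1+\alpha)t$ logical qubits such that $\tr(\Pi\rho)\ge1-15\eps/\alpha$.
\item If $F_{(1+\alpha)t}(\rho)\le1-16\eps/\alpha$, it rejects.
\end{itemize}
Its running time and number of copies are $\poly(n,1/\eps)$.
\end{theorem}

The second result allows the noise to dominate the state, and its error is additive.

\begin{theorem}\label{thm:low}
There are a constant $C$ and an algorithm that takes copies of an $n$-qubit state $\rho$ and parameters $0\le t\le n$ and $0<\eps\le\tau\le1$, and has the following guarantees. Let
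\[
t'=\frac{C(t+1)}{\tau^C}+\frac{C\,(t+\log(2/\tau))}{\eps}.
\]
\begin{itemize}
\item It either reports failure or outputs a code $\Pi$ with at most $t'$ logical qubits.
\item If $F_t(\rho)\ge\tau$, then with probability at least $9/10$ it outputs a code with $\tr(\Pi\rho)\ge F_t(\rho)-\eps$.
\end{itemize}
Its running time and number of copies are $(2n)^{O(\log(2/\tau))}\cdot\poly(1/\eps)$.
\end{theorem}

Estimating $\tr(\Pi\rho)$ turns this into a tester. For any constants $0<\tau_2<\tau_1\le1$, one can distinguish $F_t(\rho)\ge\tau_1$ from $F_{O(t+1)}(\rho)\le\tau_2$ in polynomial time, for every $t$.

Finally, we apply this to pseudorandom states~\cite{JLS18}. Preparing them \emph{exactly} takes $\Omega(n)$ non-Clifford gates~\cite{GIKL24}. For preparing them to constant fidelity, the stabilizer fidelity test of~\cite{GIKL23} gives only $\omega(\log n)$.

\begin{theorem}\label{thm:prs}
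For every $\tau\in(0,1]$ there are $\beta>0$ and a polynomial-time algorithm with the following guarantees for all large $n$.
\begin{itemize}
\item It accepts every $\rho$ with $F_{\beta n}(\rho)\ge\tau$ with probability at least $2/3$.
\item It accepts a Haar-random state with probability at most $1/3$.
\end{itemize}
Hence an ensemble is not pseudorandom if each of its states has fidelity $\tau$ with the output of a circuit of Clifford gates and at most $\beta n/2$ other single-qubit gates.
\end{theorem}

\begin{remark}[On the extra logical qubits]
The slack cannot be removed entirely. Let $\rho$ be the classical state of $(a,\langle a,s\rangle+e,0^{n-t-1})$, where $a\in\F^t$ is uniform and $e=1$ with probability $\eta$. Then $F_t(\rho)\ge1-\eta$. If the label is replaced by a uniform bit, then $F_t(\rho)\le1/2$. So a polynomial-time tolerant tester with $t'=t=n^{\Omega(1)}$ would give a quantum algorithm for decisional learning parity with noise (a related connection appears in~\cite{CGYZ25}). We do not claim that our tradeoffs are optimal. For $t=O(\log n)$ and constant $\eps$, the algorithm of~\cite{CGYZ25} is already efficient and needs no slack. We also learn only the code, since the state inside it may need $2^{\Omega(t)}$ bits to describe.
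\end{remark}

\subsection{Overview and techniques}

Bell difference sampling turns copies of $\rho$ into samples from a distribution $q$ on $\F^{2n}$. A code with $t$ logical qubits and fidelity $\tau$ yields a subspace $V^*$ of dimension $n+t$ with $q(V^*)\ge\tau^4$. We therefore need to find a subspace of large mass and small dimension, when the remaining samples are arbitrary.

\paragraph{A price in place of a constraint.}
Our starting point is an idea of Blais, Canonne, Eden, Levi and Ron~\cite{BCELR16} from tolerant junta testing. They face a hard problem, minimizing influence under a cardinality constraint, and replace the constraint by a linear penalty. What remains is unconstrained submodular minimization, which is efficient and survives sampling error. The cost is that $k$ variables become $O(k)$. We do the same with subspaces, minimizing $\lambda\dim A-q(A)$. Here it is the constrained quantity, rank, that is submodular. Submodular minimization was also used for subspace recovery over the reals by Hardt and Moitra~\cite{HM13}.

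\paragraph{Raising the price.}
One minimization does not suffice. To get within $O(t)$ dimensions of $V^*$ we want $\lambda\approx\eps/t$, but $V^*$ itself has dimension above $n$, so at this price the zero subspace may well be the minimizer. We start instead with $\lambda\approx1/n$. The minimizer $W$ then has dimension at most $3n/2$ and contains its symplectic complement. Passing to $W/W^\perp$ gives an instance of half the size, in which we can double the price. The bound $q(y)\le2^{-n}$ shows that a round on an instance of size $m$ loses only $O(t/m)$ of the mass of $V^*$, so the losses form a geometric series.

\paragraph{Lifting and differentiating.}
When $q(V^*)<1/2$, the subspace $V^*$ may have less mass per dimension than the whole space, and then no price singles it out. We therefore minimize after mapping each sample to its vector of monomials of degree at most $\ell=O(\log(2/\tau))$. Such lifts were used by Bhaskara et al.~\cite{BCPV19} for smoothed outliers over the reals. Chen, De and Vijayaraghavan~\cite{CDV21} used them, with the rank bound in Fact~\ref{fact:rank}, for a mixture of two uniform distributions on subspaces over $\F$.

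With arbitrary outliers, the minimizer describes an algebraic variety, which need not resemble a subspace. Our main technical step extracts a subspace from it by taking derivatives. The directions with a large derivative span at most $3n/2$ dimensions. If they carry a good part of the mass of $V^*$, we have found our subspace. If not, differentiating along a sample from $V^*$ lowers the degree by one and the normalized size of the minimizer by a constant factor. The bound $q(y)\le2^{-n}$ prevents this from happening $\ell-1$ times.

\subsection{Organization of the paper}

Section~\ref{sec:prelim} contains definitions, and Section~\ref{sec:quot} the passage to smaller instances. Section~\ref{sec:span} gives the minimization primitive, from which Section~\ref{sec:high} derives Theorem~\ref{thm:high}. Section~\ref{sec:lift} solves the classical subspace problem behind Theorem~\ref{thm:low}. That theorem and Theorem~\ref{thm:prs} are proved in Section~\ref{sec:low}.

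\section{Preliminaries}\label{sec:prelim}

\subsection{Stabilizer codes}

For $x=(a,b)\in\F^{2n}$ let $P_x=i^{a\cdot b}X^aZ^b$ be the corresponding Hermitian Pauli operator. The symplectic form is defined by $P_xP_y=(-1)^{[x,y]}P_yP_x$, and $\perp$ always refers to this form. A subspace $H$ is \emph{isotropic} if $H\subseteq H^\perp$, and \emph{coisotropic} if $H^\perp\subseteq H$.

\begin{definition}[Codes and syndromes]
Let $H$ be isotropic with a fixed basis, and put $n_H=n-\dim H$. Measuring $P_h$ for every basis vector $h$ gives a \emph{syndrome} $s\in\F^{\dim H}$. The projector $\Pi_{H,s}$ of this outcome is a \emph{stabilizer code with $n_H$ logical qubits}. We write $p_H(s)=\tr(\Pi_{H,s}\rho)$.
\end{definition}

This measurement takes polynomial time. For $x\in H$, the eigenvalue of $P_x$ on $\Pi_{H,s}$ is $-1$ raised to an affine function of $s$, and every linear part arises from some $x$. Hence, for an affine subspace $S$ of syndromes, $\sum_{s\in S}\Pi_{H,s}$ is a code with $n_H+\dim S$ logical qubits.

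\paragraph{Notation.}
Logarithms are binary, and $\binom d{\le j}=\sum_{i\le j}\binom di$. A \emph{subdistribution} is a measure of total mass at most $1$. A sample from it is \emph{blank} with the remaining probability. Every subroutine uses fresh samples. For the analysis we fix a code $\Pi^*$ that attains $F_t(\rho)$. Enlarging it if necessary, we assume that its isotropic subspace $H^*$ has dimension exactly $n-t$. We put $V^*=(H^*)^\perp$.

\subsection{Bell difference sampling}

The map $x\mapsto P_x^{\otimes4}$ is a group homomorphism. These operators can therefore be measured jointly on $\rho^{\otimes4}$, and the outcome is a character $x\mapsto(-1)^{[x,y]}$. This is Bell difference sampling~\cite{Mon17,GNW21}, and it takes polynomial time. The distribution $q$ of $y$ satisfies
\[
\mathbf{E}_{y\sim q}\,(-1)^{[x,y]}=\tr(P_x\rho)^4\qquad\text{for all }x.
\]
We need three standard properties of $q$.

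\begin{lemma}\label{lem:bell}
For every state $\rho$ the following hold.
\begin{enumerate}
\item[(i)] $q(y)\le2^{-n}$ for all $y$.
\item[(ii)] For isotropic $H$, $\max_sp_H(s)^4\le q(H^\perp)\le\max_sp_H(s)$. In particular, $q(V^*)\ge F_t(\rho)^4$.
\item[(iii)] Every subspace $W$ with $q(W)>1/2$ is coisotropic.
\end{enumerate}
\end{lemma}

\begin{proof}
By Fourier inversion, $q(y)\le4^{-n}\sum_x\tr(P_x\rho)^2=2^{-n}\tr(\rho^2)$, which gives (i). For (ii), $q(H^\perp)$ is the probability that four independent samples from $p_H$ sum to zero. For (iii), suppose that $x,x'\in W^\perp$ and $[x,x']=1$. Then $P_x,P_{x'},P_{x+x'}$ pairwise anticommute, so their squared expectations sum to at most $1$. Hence
\[
q(W)\le q(\{x,x'\}^\perp)=\tfrac14\big(1+\tr(P_x\rho)^4+\tr(P_{x'}\rho)^4+\tr(P_{x+x'}\rho)^4\big)\le\tfrac12.\qedhere
\]
\end{proof}

\section{From $n$ qubits to a quotient}\label{sec:quot}

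Both algorithms grow an isotropic subspace $H$, and work in the symplectic space $E_H=H^\perp/H$ of dimension $2n_H$. Let $\mu_H$ be the subdistribution on $E_H$ obtained by drawing $y\sim q$ and returning $y+H$ if $y\in H^\perp$, and a blank otherwise. The target becomes
\[
V_H=\big((V^*\cap H^\perp)+H\big)/H .
\]
For a subspace $W\subseteq E_H$, let $\widetilde W\subseteq H^\perp$ be its preimage, so that $\mu_H(W)=q(\widetilde W)$. The next lemma shows that the new instance has the same form as the original one, even if $H\not\subseteq H^*$.

\begin{lemma}\label{lem:quot}
For every isotropic $H$ the following hold.
\begin{enumerate}
\item[(i)] $\mu_H(y)\le2^{-n_H}$ for all $y\in E_H$.
\item[(ii)] $V_H$ is coisotropic and $\dim V_H\le n_H+t$.
\item[(iii)] $\mu_H(V_H)\ge q(V^*\cap H^\perp)$ and $\mu_H(E_H\setminus V_H)\le1-q(V^*)$.
\item[(iv)] For every subspace $W\subseteq E_H$, $q(V^*\cap\widetilde W)\ge q(V^*\cap H^\perp)-\mu_H(V_H\setminus W)$.
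\end{enumerate}
\end{lemma}

\begin{proof}
A coset of $H$ has $2^{n-n_H}$ elements, so (i) follows from Lemma~\ref{lem:bell}(i). Items (iii) and (iv) hold because $V^*\cap H^\perp$ maps into $V_H$. For (ii), since $H\subseteq H^\perp$ and $H^*\subseteq V^*$,
\[
\big((V^*\cap H^\perp)+H\big)^\perp=(H^*+H)\cap H^\perp=(H^*\cap H^\perp)+H\subseteq(V^*\cap H^\perp)+H .
\]
Moreover, $\dim(V^*\cap H^\perp)=2n-\dim(H^*+H)=n_H+t+\dim(H\cap H^*)$. Passing to the quotient subtracts $\dim(H\cap V^*)\ge\dim(H\cap H^*)$.
\end{proof}

\section{Submodular minimization with a price on dimension}\label{sec:span}

The following primitive is our counterpart of the penalized minimization in~\cite[Section 4]{BCELR16}. Its inputs are a subdistribution $\nu$ on $\F^D$, a subspace $A_0$, a rational price $\lambda>0$, an accuracy $\xi$ and a failure probability $\delta$.

\begin{algorithm}[H]
\caption{$\Span(\nu,A_0,\lambda,\xi)$}
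\begin{algorithmic}[1]
\State Draw $N=O((D^2+\log(1/\delta))/\xi^2)$ samples from $\nu$. Let $u_i$, $i\in I$, be the non-blank ones.
\State For $X\subseteq I$ put $A_X=A_0+\spn\{u_i:i\in X\}$ and $g(X)=\lambda\dim A_X-|X|/N$.
\State \Return $A_X$ for a minimizer $X$ of $g$.
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:span}
$\Span$ runs in time polynomial in $D$, $1/\xi$, $\log(1/\delta)$ and the bit length of $\lambda$. With probability at least $1-\delta$, its output $A$ satisfies, for all subspaces $B$,
\begin{align}
\nu(B\setminus A)&\le\lambda\dim\big(B/(A\cap B)\big)+\xi,\label{eq:a}\\
\dim A&\le\dim(A_0+B)+\big(\nu(\F^D\setminus B)+\xi\big)/\lambda.\label{eq:b}
\end{align}
\end{lemma}

\begin{proof}
The function $g$ is a positive multiple of a rank function plus a modular function. So it is submodular, and can be minimized in polynomial time~\cite{GLS81}. There are at most $2^{D^2}$ subspaces. By Hoeffding's inequality, with probability $1-\delta$ the empirical measure $\hat\nu$ is within $\xi/2$ of $\nu$ on all of them. For a subspace $B'\supseteq A_0$,
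\[
\lambda\dim A-\hat\nu(A)\le g(X)\le g(\{i:u_i\in B'\})\le\lambda\dim B'-\hat\nu(B').
\]
Hence $\nu(B')-\nu(A)\le\lambda(\dim B'-\dim A)+\xi$. Taking $B'=A+B$ gives~\eqref{eq:a}. Taking $B'=A_0+B$ gives~\eqref{eq:b}.
\end{proof}

When the last argument is omitted we take $\xi=\lambda$. In that case~\eqref{eq:a}, and~\eqref{eq:b} with $B=0$, give
\begin{equation}\label{eq:default}
\nu(B\setminus A)\le\lambda\Big(\dim\big(B/(A\cap B)\big)+1\Big),\qquad\dim A\le\dim A_0+\frac1\lambda+1 .
\end{equation}

\section{Tolerant testing at high fidelity}\label{sec:high}

Let $N_i=2^i\alpha t/(80\eps)$, so that $N_0\ge4t$. Let $k\ge0$ be the least integer with $N_k\ge n$. Put $\lambda_i=1/(16N_i)$ and $\xi=\eps/(k+1)$.

\begin{algorithm}[H]
\caption{High-Fidelity Tester}
\begin{algorithmic}[1]
\State $H\gets0$.
\For{$i=k,k-1,\dots,0$}
\State $W\gets\Span(\mu_H,0,\lambda_i,\xi)$.
\State Reject if $\widetilde W$ is not coisotropic. Otherwise set $H\gets\widetilde W^\perp$.
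\EndFor
\State Reject if $n_H>(1+\alpha)t$.
\State Let $s$ be the most frequent of $O(1)$ samples from $p_H$, and put $\Pi=\Pi_{H,s}$.
\State Estimate $\tr(\Pi\rho)$ to within $\eps/(3\alpha)$. Accept and output $\Pi$ if the estimate is at least $1-15.5\eps/\alpha$. Otherwise reject.
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:high}]
There are $O(\log(2n))$ rounds, so the time is polynomial. We set the failure probabilities of the randomized steps to sum to at most $1/10$, and assume that none fails. If the algorithm accepts, then $F_{(1+\alpha)t}(\rho)>1-16\eps/\alpha$. This proves the second item.

Now let $F_t(\rho)\ge1-\eps$, so that $q(V^*)\ge1-4\eps$. We show that at the start of round $i$,
\begin{equation}\label{eq:inv}
n_H\le N_i\qquad\text{and}\qquad q(V^*\cap H^\perp)\ge1-4\eps-\sum_{j=i+1}^k(\lambda_jt+\xi).
\end{equation}
This holds for $i=k$. Since $\sum_j\lambda_jt\le t/(8N_0)=10\eps/\alpha$, the second bound is always at least $1-15\eps/\alpha>0.95$.

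Assume~\eqref{eq:inv} and write $V=V_H$ and $\mu=\mu_H$. By~\eqref{eq:a},
\[
\mu(V\setminus W)\le2n_H\lambda_i+\xi\le\tfrac18+\xi,
\]
and so $\mu(V\cap W)>1/2$. By Lemma~\ref{lem:quot}(i), $V\cap W$ has more than $2^{n_H-1}$ elements, and hence dimension at least $n_H$. Thus $\dim(V/(V\cap W))\le t$, and applying~\eqref{eq:a} again gives the sharper bound $\mu(V\setminus W)\le\lambda_it+\xi$.

By Lemma~\ref{lem:bell}(iii), $H'=\widetilde W^\perp$ is isotropic. By Lemma~\ref{lem:quot}(iv), it satisfies the second part of~\eqref{eq:inv} with $i-1$ in place of $i$. By~\eqref{eq:b} with $B=V$ and Lemma~\ref{lem:quot}(ii)--(iii),
\[
n_{H'}=\dim W-n_H\le t+(4\eps+\xi)/\lambda_i\le t+80\eps N_i .
\]
For $i\ge1$ this is at most $N_i/4+N_i/4=N_{i-1}$. For $i=0$ it equals $(1+\alpha)t$.

The final $H$ thus has $n_H\le(1+\alpha)t$ and $q(H^\perp)\ge1-15\eps/\alpha$. By Lemma~\ref{lem:bell}(ii), some syndrome has probability at least $1-15\eps/\alpha>0.95$. The algorithm finds it and accepts.
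\end{proof}

\section{Finding a subspace among a majority of outliers}\label{sec:lift}

This section is entirely classical. Throughout, $c$ is a sufficiently large absolute constant.

\begin{proposition}\label{prop:list}
Let $w\in(0,1/2]$, $t\ge0$ and $m\ge(t+1)w^{-c}$. Let $\mu$ be a subdistribution on $\F^{2m}$ with $\mu(y)\le2^{-m}$ for all $y$. Let $V$ be an unknown subspace with $\dim V\le m+t$ and $\mu(V)\ge w$. Given samples from $\mu$, one can compute in time $m^{O(\log(1/w))}\poly(\log(1/\delta))$ a list of at most $32/w$ subspaces of dimension at most $3m/2$. With probability at least $1-\delta$, some $W$ in the list has $\mu(V\cap W)\ge w^2/1024$.
\end{proposition}

\subsection{Lifts and their derivatives}

Let $L_j$ be the $\F$-vector space with one coordinate for each $S\subseteq[2m]$ with $|S|\le j$. Define $\phi_j:\F^{2m}\to L_j$ by $\phi_j(y)_S=\prod_{i\in S}y_i$. Its image spans $L_j$. For a set $Y\subseteq\F^{2m}$ and a subspace $U\subseteq L_j$, put
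\[
\Phi_j(Y)=\spn\phi_j(Y),\qquad Z(U)=\{y:\phi_j(y)\in U\}.
\]
If $Y$ is a subspace, then $\dim\Phi_j(Y)=\binom{\dim Y}{\le j}$. No set of the same size has smaller rank.

\begin{fact}[\cite{KS05,BHL12}]\label{fact:rank}
If $|Y|\ge2^d$ for an integer $d\ge0$, then $\dim\Phi_j(Y)\ge\binom d{\le j}$.
\end{fact}

Each coordinate of $\phi_j(x+y)+\phi_j(y)$ is a polynomial of degree less than $j$ in $y$. So there is a unique linear map $D_x:L_{j-1}\to L_j$ with
\[
D_x\phi_{j-1}(y)=\phi_j(x+y)+\phi_j(y)\qquad\text{for all }y.
\]

\begin{lemma}\label{lem:slice}
Let $j\ge2$.
\begin{enumerate}
\item[(i)] If $x\ne0$, then $\dim\ker D_x=\binom{2m-1}{\le j-2}$.
\item[(ii)] If $x_1,\dots,x_r$ are linearly independent and $U\subseteq L_j$ is a subspace, then
\[
\sum_{i=1}^r\dim(U\cap\im D_{x_i})\le j\dim U .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
An invertible linear map $T$ on $\F^{2m}$ induces invertible maps $T_j$ on $L_j$ with $T_j\phi_j(y)=\phi_j(Ty)$, and $T_jD_x=D_{Tx}T_{j-1}$. So we may assume that the given vectors are standard basis vectors $e_i$. Now $(D_{e_i}u)_S$ equals $u_{S\setminus\{i\}}$ if $i\in S$, and $0$ otherwise. Hence both the kernel and the image of $D_{e_i}$ consist of the vectors, in $L_{j-1}$ and $L_j$ respectively, supported on sets that contain $i$. This gives (i).

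For (ii), order the coordinates of $L_j$. Call $S$ a \emph{pivot} of a subspace if it is the first nonzero coordinate of one of its vectors. The number of pivots of a subspace equals its dimension. Every pivot of $U\cap\im D_{e_i}$ is a pivot of $U$ that contains $i$. Each pivot of $U$ contains at most $j$ indices.
\end{proof}

We now fix parameters. Let $\ell=O(\log(1/w))$ be the least integer with $(2/3)^{\ell-1}\cdot9/w\le1/2$, and put
\[
b_j=\frac{m^j}{j!},\qquad\theta=\frac{w^2}{500\ell},\qquad d=\lfloor m-\log(2/w)\rfloor .
\]
For $1\le j\le\ell$ we have $b_j\ge m$, together with the elementary estimates
\[
\binom d{\le j}\ge\Big(1-\frac{j(m-d+j)}m\Big)b_j,\qquad
\binom{m+t}{\le j}\le\frac{(1+t/m)^j}{1-j/m}\,b_j,\qquad
\binom{2m}{\le j-2}\le\frac{j2^{j}}m\,b_{j-1}.
\]
Both $1/\theta$ and $2^\ell$ are polynomial in $1/w$, and $m\ge(t+1)w^{-c}$. So for large $c$,
\begin{equation}\label{eq:est}
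(1-\theta)b_j\le\binom d{\le j}\le\binom{m+t}{\le j}\le(1+\theta)b_j,\qquad\binom{2m}{\le j-2}\le\theta b_{j-1},\qquad1\le\theta b_j .
\end{equation}
A set of $\mu$-mass at least $w/2$ has at least $2^d$ elements. Fact~\ref{fact:rank} therefore gives
\begin{equation}\label{eq:lower}
\mu(Y)\ge w/2\quad\Longrightarrow\quad\dim\Phi_j(Y)\ge(1-\theta)b_j .
\end{equation}

\subsection{Descending through the degrees}

Write $\mu*\mu$ for the law of the sum of two independent samples, which is blank if either sample is. Write $\phi_j(\nu)$ for the image of a subdistribution $\nu$ under $\phi_j$. Each call to $\Span$ below has failure probability $1/10$.

\begin{algorithm}[H]
\caption{Degree Descent}\label{alg:descent}
\begin{algorithmic}[1]
\State $U_\ell\gets\Span(\phi_\ell(\mu),0,w/(8b_\ell))$.
\For{$j=\ell,\ell-1,\dots,2$}
\State $U'\gets\Span(\phi_j(\mu*\mu),U_j,10/b_j)$.
\State Call $x\ne0$ \emph{heavy} if $\dim(U'\cap\im D_x)>\frac{2j}{3m}\dim U'$.
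\State Output $W_j=\Span(\mu',0,w/(16m))$, where $\mu'$ is $\mu$ restricted to the heavy vectors.
\State Draw $x\sim\mu$. Stop if $x$ is blank or zero. Otherwise set $U_{j-1}\gets D_x^{-1}(U')$.
\EndFor
\end{algorithmic}
\end{algorithm}

Heaviness is decided by linear algebra in $L_j$, so one run takes time $m^{O(\ell)}$.

\begin{lemma}\label{lem:descent}
Every $W_j$ has dimension less than $3m/2$. With probability at least $(w/3)^\ell$, some $W_j$ satisfies $\mu(V\cap W_j)\ge w/8$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:slice}(ii), the heavy vectors span a space of dimension less than $3m/2$. Since $W_j$ is spanned by heavy vectors, the first claim follows.

Call $U_j$ \emph{valid} if $\mu(V\cap Z(U_j))\ge\gamma_j$ and $\dim U_j\le K_jb_j$, where
\[
\gamma_j=\frac{3w}4-\frac{(\ell-j)w}{4\ell}\ge\frac w2,\qquad K_j=0.3+\Big(\frac23\Big)^{\ell-j}\frac9w .
\]
No $U_1$ is valid, because $K_1\le0.8$ while~\eqref{eq:lower} gives $\dim U_1\ge(1-\theta)b_1$. On the other hand, $U_\ell$ is valid if the first call to $\Span$ succeeds. Indeed, \eqref{eq:default} with $B=\Phi_\ell(V)$ and~\eqref{eq:est} give
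\[
\mu(V\setminus Z(U_\ell))\le\frac w8(1+2\theta)\le\frac w4,\qquad\dim U_\ell\le\frac{8b_\ell}w+1\le\frac{9b_\ell}w .
\]
It remains to show that, from a valid $U_j$, the remaining iterations output a suitable subspace with probability at least $(w/3)^{j-1}$. This is vacuous for $j=1$. Let $j\ge2$, and condition on the success of both calls to $\Span$ in iteration $j$, which has probability at least $0.81$.

\emph{Most sums lie in $Z(U')$.} Let $B=\Phi_j(V)$. The space $B\cap U'$ contains $\Phi_j(V\cap Z(U_j))$. By~\eqref{eq:est} and~\eqref{eq:lower}, its codimension in $B$ is at most $2\theta b_j$. So~\eqref{eq:default} gives
\[
\dim U'\le(K_j+0.1+\theta)b_j,\qquad\sum_{\substack{x,y\in V\\x+y\notin Z(U')}}\mu(x)\mu(y)\le30\theta .
\]
Call $x\in V$ \emph{typical} if $x\neq0$ and $\mu(\{y\in V:x+y\notin Z(U')\})\le w/(4\ell)$. By Markov's inequality, the other vectors of $V$ have mass at most $120\theta\ell/w+2^{-m}\le w/4$. So the typical vectors have mass at least $3w/4$. We consider two cases.

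\emph{Case 1: the heavy vectors in $V$ have mass at least $w/4$.} Apply~\eqref{eq:default} to $W_j$, with the span of all heavy vectors as $B$. The heavy vectors outside $W_j$ have mass at most $\frac w{16m}(\frac{3m}2+1)\le\frac w8$. Hence $\mu(V\cap W_j)\ge w/8$.

\emph{Case 2: they have mass less than $w/4$.} With probability at least $w/2$, the sample $x$ is typical and not heavy. We claim that $U_{j-1}$ is then valid. If $y\in V\cap Z(U_j)$ and $x+y\in Z(U')$, then
\[
D_x\phi_{j-1}(y)=\phi_j(x+y)+\phi_j(y)\in U',
\]
so $y\in Z(U_{j-1})$. Thus $\mu(V\cap Z(U_{j-1}))\ge\gamma_j-w/(4\ell)=\gamma_{j-1}$. Next, Lemma~\ref{lem:slice}(i), \eqref{eq:est} and the identity $jb_j/m=b_{j-1}$ give
\begin{align*}
\dim U_{j-1}&=\dim(U'\cap\im D_x)+\dim\ker D_x\\
&\le\Big(\frac23(K_j+0.1+\theta)+\theta\Big)b_{j-1}\le\Big(\frac23K_j+0.1\Big)b_{j-1}=K_{j-1}b_{j-1}.
\end{align*}
By induction, in both cases the conditional probability of success is at least $\frac w2(w/3)^{j-2}$. Since $0.81/2>1/3$, this completes the proof.
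\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:list}]
Run Algorithm~\ref{alg:descent} $\lceil(3/w)^\ell\ln(2/\delta)\rceil$ times. Since $m\ge3/w$, this is within the time bound. With probability $1-\delta/2$, some output $W^\circ$ has $\mu(V\cap W^\circ)\ge\gamma:=w/8$.

To shorten the list, scan it once. For each $W$, estimate to within $\gamma/4$ the mass of the part of $W$ not covered by the subspaces kept so far. Keep $W$ if the estimate is at least $\gamma/2$. With probability $1-\delta/2$ all estimates are accurate. Then each kept subspace covers new mass at least $\gamma/4$, so at most $4/\gamma=32/w$ are kept. (If more are kept, truncate the list.)

If $W^\circ$ is kept, we are done. Otherwise its uncovered mass is less than $3\gamma/4$, so the kept subspaces cover mass at least $\gamma/4$ of $V$. One of them covers at least $\gamma^2/16=w^2/1024$.
\end{proof}

\section{Learning the code at every fidelity}\label{sec:low}

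In this section we put
\[
w=\tau^4/2,\qquad m_0=(t+1)w^{-c},\qquad a=t+10+2\log(1/w).
\]
For large $c$ we have $m_0\ge15(2a+1)$ and $60a\le wm_0$.

\subsection{Shrinking the instance}

Proposition~\ref{prop:list} captures only a small part of the target. One more minimization recovers nearly all of it.

\begin{lemma}\label{lem:shrink}
Given an isotropic $H$ with $m=n_H\ge m_0$, one can compute in time $n^{O(\log(1/w))}\poly(\log(1/\delta))$ a list of at most $32/w$ isotropic subspaces $H'\supseteq H$ with $n_{H'}\le2m/3$. If $q(V^*\cap H^\perp)\ge w$, then with probability at least $1-\delta$ one of them satisfies
\[
q(V^*\cap H'^\perp)\ge q(V^*\cap H^\perp)-20a/m .
\]
\end{lemma}

\begin{proof}
Run the algorithm of Proposition~\ref{prop:list} on $\mu=\mu_H$. For each $W$ in its list, compute
\[
W'=\Span(\mu,W,10/m),\qquad G=W'\cap W'^\perp\subseteq E_H .
\]
If $\dim G\ge m/3$, output $H'=\widetilde G$. This subspace is isotropic, contains $H$, and has $n_{H'}=m-\dim G\le2m/3$.

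Suppose that $q(V^*\cap H^\perp)\ge w$. By Lemma~\ref{lem:quot}, the proposition applies with $V=V_H$. Let $W$ satisfy $\mu(V\cap W)\ge w^2/1024$. Then $\dim(V\cap W)\ge m-10-2\log(1/w)$, so $\dim(V/(V\cap W'))\le a$. By~\eqref{eq:default},
\[
\mu(V\setminus W')\le20a/m,\qquad\dim W'^\perp\ge0.4m-1 .
\]
The space $J=(W'+V)^\perp$ has codimension at most $a$ in $W'^\perp$. It is isotropic, because it lies in $V^\perp$. Choose a complement of $J$ in $W'^\perp$. The vectors of $J$ orthogonal to this complement have codimension at most $a$ in $J$. They are orthogonal to all of $W'^\perp$, so they lie in $G$. Hence $\dim G\ge0.4m-1-2a\ge m/3$, and $H'$ is output.

Finally, $W'\subseteq G^\perp$, so $H'^\perp$ contains the preimage of $W'$. Lemma~\ref{lem:quot}(iv) gives the stated bound.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:low}}

Let $r=t+\lceil\log(1/w)\rceil$ and $\lambda=\eps/(2(r+2))$.

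\begin{algorithm}[H]
\caption{Code Learner}
\begin{algorithmic}[1]
\State Build a tree with root $H=0$. A node with $n_H<m_0$ is \emph{final}. The children of any other node are given by Lemma~\ref{lem:shrink}.
\For{each final node $H$}
\State $A\gets\Span(\nu,0,\lambda)$, where $\nu$ is the law of $(1,s)$ for $s\sim p_H$.
\State Put $S=\{s:(1,s)\in A\}$. If $S\ne\emptyset$ and $\dim S\le1/\lambda$, record the code $\sum_{s\in S}\Pi_{H,s}$.
\EndFor
\State Estimate $\tr(\Pi\rho)$ to within $\eps/4$ for each recorded $\Pi$. Output the best one, or report failure if there is none.
\end{algorithmic}
\end{algorithm}

\paragraph{Complexity and size of the code.}
The tree has depth at most $\log_{3/2}n$ and branching at most $32/w$, so it has $n^{O(\log(1/w))}$ nodes. Within the claimed time, we can make the probability that any subroutine or estimate fails at most $1/10$. We assume that none does. Each $S$ is an affine subspace, so every recorded code has at most $m_0+1/\lambda$ logical qubits. This is at most $t'$ for a suitable $C$.

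\paragraph{A good final node exists.}
Suppose that $F_t(\rho)\ge\tau$, so that $q(V^*)\ge2w$. Starting from the root, repeatedly move to the child provided by Lemma~\ref{lem:shrink}. At the non-final nodes of this path, the values of $n_H$ are at least $m_0$ and decrease by a factor of at least $3/2$. Their reciprocals therefore sum to at most $3/m_0$, and the total loss at any stage is at most $60a/m_0\le w$. So the hypothesis $q(V^*\cap H^\perp)\ge w$ of the lemma holds throughout, and the path ends at a final node $H$ that satisfies it.

\paragraph{This node yields a good code.}
By Lemma~\ref{lem:bell}(i), $\dim(V^*\cap H^\perp)\ge n-\log(1/w)$. Taking complements gives $\dim(H^*+H)\le n+\log(1/w)$, and hence
\[
\dim\big(H/(H\cap H^*)\big)\le r .
\]
Consider the joint eigenspace of $\{P_x:x\in H\cap H^*\}$ that contains $\Pi^*$. Its projector is $\sum_{s\in S^*}\Pi_{H,s}$ for an affine subspace $S^*$ of dimension at most $r$. In particular, $p_H(S^*)\ge\tr(\Pi^*\rho)=F_t(\rho)$.

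Apply~\eqref{eq:default} with $B=\spn\{(1,s):s\in S^*\}$, which has dimension at most $r+1$. We get
\[
p_H(S^*\setminus S)\le\lambda(r+2)=\eps/2,
\]
so $p_H(S)\ge F_t(\rho)-\eps/2>0$. Also $\dim S=\dim A-1\le1/\lambda$. Thus this code is recorded, and the last step loses at most another $\eps/2$. \qed

\subsection{Proof of Theorem~\ref{thm:prs}}

Run the Code Learner with $t=\lfloor\beta n\rfloor$ and $\eps=\tau/2$. Choose $\beta$ so that $t'\le n/2$ for all large $n$. If a code $\Pi$ is returned, estimate $\tr(\Pi\rho)$ to within $\tau/16$, with failure probability $1/20$. Accept if the estimate is at least $\tau/4$, and reject in all other cases. If $F_{\beta n}(\rho)\ge\tau$, this accepts with probability at least $0.85$.

Now let $\psi$ be Haar-random, and fix a code $\Pi$ with at most $n/2$ logical qubits. The function $\langle\psi|\Pi|\psi\rangle$ is $2$-Lipschitz in $\psi$ and has mean at most $2^{-n/2}$. By L\'evy's lemma, it exceeds $\tau/8$ with probability $\exp(-\Omega(\tau^22^n))$. There are $2^{O(n^2)}$ codes, so $F_{n/2}(\psi)\le\tau/8$ with probability $1-o(1)$. The algorithm thus accepts with probability at most $1/20+o(1)$.

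The last statement of the theorem follows because $k$ single-qubit non-Clifford gates give nullity at most $2k$~\cite{GIKL25}. \qed

\end{document}
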